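\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathfrak p}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

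\title{The Chebotarev error term over a fixed finite field:\\ limit laws without linear independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix any prime power $q$. We prove that the error term for primes of $\F_q[T]$ in progressions to a prime modulus of large degree has an asymptotically Gaussian limiting distribution. This holds for almost all residue classes and for all moduli outside a very sparse set. No hypothesis on the zeros of $L$-functions is made. We deduce the limit law of the Chebotarev error term in two non-abelian families. In the first, which has doubly transitive Frobenius groups, the law is Gaussian although the moments are not. In the second the law itself is not Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a fixed power of a prime $p$, let $K$ be a rational function field over $\F_q$, and let $L/K$ be a Galois extension with group $G$ and constant field $\F_q$. For $g\in G$ with conjugacy class $C_g$, the normalized error term in the Chebotarev density theorem is
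$$
E(n;L/K,g):=q^{-\frac n2}\Big(\frac{|G|}{|C_g|}\sum_{\substack{j\deg\p=n\\ \varphi_\p^j\in C_g}}\deg \p-q^n\Big).
$$
Here $\p$ runs over the unramified places and $\varphi_\p$ is the Frobenius. By Weil's theorem,
\begin{equation}\label{eq:explicit}
E(n;L/K,g)=-\sum_{1\neq\chi\in\Irr(G)}\overline\chi(g)\,t_n(\chi)+o_{n\to\infty}(1),\qquad t_n(\chi):=\sum_{\theta\in\cZ_\chi}\e(n\theta),
\end{equation}
where $\e(x)=\exp(2\pi ix)$ and $\cZ_\chi\subset \R/\Z$ is the multiset of angles of the inverse roots $\sqrt q\,\e(\theta)$ of the Artin $L$-function of $\chi$. By the Kronecker--Weyl theorem the error term has a limiting distribution as $n$ ranges over $[1,X]$ and $X\to\infty$. We ask what becomes of this distribution when $L$ grows.

The answer depends on the linear relations between the angles, and central limit theorems for such distributions have rested on the hypothesis LI that there are no relations other than the obvious ones. This is the case for the results of Hooley~\cite{Ho} and of Rubinstein and Sarnak~\cite{RS} on primes in progressions, of Fiorilli and Jouve~\cite{FJ} on number fields, and of Cha~\cite{Cha} on progressions in $\F_q[T]$. Without LI, La Bret\`eche, Fiorilli and Jouve~\cite{BF,BFJ1,BFJ2} obtained lower bounds for the moments over number fields by a positivity argument. In~\cite{BFJ2} they showed under GRH that the moments over $g\in G$ are not Gaussian for certain doubly transitive Frobenius groups. Lower bounds for moments do not determine a limit law, however. Over function fields, LI is known for most members of some families when $q\to\infty$, by work of Kowalski~\cite{Ko} and others~\cite{CFJ,PG,BDKL}. As Perret-Gentil~\cite{PG} points out, this method reaches only a small subset of the characters to a given modulus at a time. It also gives no information when $q$ is fixed.

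We prove a central limit theorem for every fixed $q$, with no hypothesis. Let $P\in\F_q[T]$ be a prime (a monic irreducible polynomial) of degree $m$, and put
$$K=\F_q(T),\qquad R=\F_q[T]/(P),\qquad N=|R^\times|=q^m-1.$$
Let $K_P$ be the splitting field of the Carlitz polynomial $C_P(X)$. Then $\Gal(K_P/K)=R^\times$, and the Frobenius at a prime $Q\ne P$ is $Q\bmod P$ (see~\cite[Ch.~12]{Ro}). Thus
$$X_P(n,a):=\frac{E(n;K_P/K,a)}{\sqrt{Nm}},\qquad \V_P(n):=\frac1N\sum_{a\in R^\times}X_P(n,a)^2$$
are the normalized error term and variance for primes in progressions modulo $P$. Distances between probability measures are taken in the L\'evy--Prokhorov metric.

\begin{theorem}\label{th:main}
Let $q$ be any prime power and let $0<\eps<1$. There is a set $\mathcal E_\eps$ of primes, with $O(q^{\eps m})$ elements of each degree $m$, such that the following holds as $m\to\infty$, uniformly for $P\notin\mathcal E_\eps$.
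\begin{enumerate}
\item Fix $w\geq1$. For all but $o(N^w)$ tuples $(a_1,\dots,a_w)\in (R^\times)^w$, the limiting distribution of $n\mapsto(X_P(n,a_1),\dots,X_P(n,a_w))$ is within $o(1)$ of the standard Gaussian on $\R^w$.
\item For all $n$ outside a set of upper density $o(1)$, we have $\V_P(n)=1+o(1)$, and the distribution of $X_P(n,a)$ over $a\in R^\times$ is within $o(1)$ of $\cN(0,1)$.
\end{enumerate}
\end{theorem}

Part (2) gives, for almost all degrees $n$, the analogues of Hooley's conjecture on the variance and of the Gaussian conjecture of~\cite{BF}. The variance had been computed by Keating and Rudnick~\cite{KR} in a different regime, where $m$ and $n$ are fixed and $q\to\infty$. We need the exceptional set only to show that $\V_P(n)$ is concentrated.

\begin{theorem}\label{th:all}
As $m\to\infty$, uniformly over all primes $P$ of degree $m$, the distribution of $X_P(n,a)$ over $a\in R^\times$ is within $o(1)$ of $\cN(0,\V_P(n))$ for all $n$ outside a set of upper density $o(1)$.
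\end{theorem}

We turn to non-abelian groups. As in~\cite{BFJ2} we average over both variables, and we write $E(L/K)$ for a random variable with the limiting distribution of $E(n;L/K,g)$ when $g$ is uniform in $G$. The first family below is the Carlitz analogue of the radical extensions of that paper.

\begin{theorem}\label{th:nonab}
Let $0<\eps<1/p$, and let $m\to\infty$ with $P\notin\mathcal E_\eps$.
\begin{enumerate}
\item The splitting field $L$ of $C_P(X)-1/T$ over $K$ has the doubly transitive Frobenius group $R\rtimes R^\times$ as Galois group. We have $\E[E(L/K)^4]\gg N^2\,\E[E(L/K)^2]^2$, and yet $E(L/K)/\sqrt{Nm}$ converges in law to $\cN(0,1)$.
\item Infinitely many $P\notin\mathcal E_\eps$ satisfy $P(T+1)=P(T)$. For these, $K_P$ is Galois over $K_0=\F_q(T^p-T)$, and $E(K_P/K_0)/\sqrt{Nm}$ converges in law to $\frac1p\cN(0,1)+(1-\frac1p)\delta_0$.
\end{enumerate}
\end{theorem}

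The main input is a statement about the polynomials $L(u,\chi)=\sum_{f\text{ monic}}\chi(f)u^{\deg f}$, which have degree $m-1$ for $\chi\neq1$. Put $\zeta=\e(1/N)$.

\begin{theorem}\label{th:factor}
Uniformly over all primes $P$ of degree $m$, the largest degree of an irreducible factor of $L(u,\chi)$ over $\Q(\zeta)$ is $m-o(m)$ on average over the non-trivial characters $\chi$ modulo $P$.
\end{theorem}

Here is how this replaces LI. The product of the inverse roots of $L(u,\chi)$ is essentially a Gauss sum. By Theorem~\ref{th:factor}, the norm to $\Q(\zeta)$ of a multiplicative relation between roots is an approximate relation between Gauss sums. Such relations can be counted with Stickelberger's theorem (for exact relations, compare~\cite{RL}). They force the characters involved to come in conjugate pairs, apart from negligibly many exceptions, and this gives Theorem~\ref{th:all}. The remaining relations govern the fluctuations of the variance. We control them through the Newton polygons of a few well chosen conjugates. The use of Newton polygons to exclude relations between Frobenius eigenvalues goes back to Zarhin~\cite{Za}.

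\begin{remark}
The method uses the Galois action on the zeros, so it says nothing about number fields. It does not treat a prescribed residue class, and we obtain no rate of convergence.
\end{remark}

Theorems~\ref{th:factor}, \ref{th:all}, \ref{th:main} and~\ref{th:nonab} are proved in this order in \S\S\ref{sec:factor}--\ref{sec:nonab}. Throughout, $m$ is large and all estimates are uniform in $P$. We write $A\lesssim B$ for $|A|\leq q^{o(m)}B$. The number $d(N)$ of divisors of $N$ and the ratio $N/\phi(N)$ are $\lesssim1$. By inclusion--exclusion,
\begin{equation}\label{eq:sieve}
|\{1\leq x\leq X:(a+bx,N)=1\}|\geq X\phi(N)/N-d(N)\qquad\text{if }(a,b,N)=1.
\end{equation}
The sets of monic polynomials and of primes of degree $n$ are $\M_n$ and $\cP_n$. The symbol $\E$ denotes an average, and $\E_n$ is the Ces\`aro mean over $n\geq 1$.

\section{Large irreducible factors: Proof of Theorem~\ref{th:factor}}\label{sec:factor}

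We will show that in any factorization of $L(u,\chi)$, the zeros of one factor are uncorrelated with the large primes. We then show that a positive proportion of the zeros cannot behave in this way.

Identify $R$ with the set of polynomials of degree $<m$. Fix a valuation $v$ of $\overline\Q\subset\C$ with $v(q)=1$, and an embedding of $R$ in its residue field. Let $\omega$ be the corresponding Teichm\"uller character, so that the characters of $R^\times$ are the $\omega^k$ with $k\in\Z/N\Z$. For $\chi\neq1$ the inverse roots of $L(u,\chi)$ are the numbers $\sqrt q\,\e(\theta)$ with $\theta\in\cZ_\chi$, together with $1$ if $\chi$ is trivial on $\F_q^\times$. We put $\cZ_1=\emptyset$. The $n$-th power sum of these roots is at most $\min(q^n,mq^{n/2})$ in modulus. Hence for fixed $\delta>0$,
\begin{equation}\label{eq:lindelof}
\log L(u,\chi)=o(m)\qquad(|u|=q^{-\frac12-\delta},\ \chi\neq1).
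\end{equation}

An element $F$ of the group algebra $\C[R^\times]$ has coefficients $F[x]$ and values $F(\chi)=\sum_xF[x]\chi(x)$. We identify $F$ with the function $\chi\mapsto F(\chi)$. The norms $\|F\|_1$, $\|F\|_2$, $\|F\|_\infty$ always refer to the coefficients. In this section $\E$ without a subscript is the average over all $\chi$, so that
$$\|F\|_2^2=\E|F|^2,\qquad |F(\chi)|\leq\|F\|_1,\qquad |\E[FG]|\leq\|F\|_1\|G\|_\infty.$$
We write $F_l$ for the coefficient of $u^l$ in a Laurent polynomial $F$ over $\C[R^\times]$. Put
$$\Theta=\sum_{l<m}\sum_{f\in\M_l}[f]u^l,\qquad \Lambda=\sum_{l<m}\sum_{f\in\M_l}\Lambda(f)[f]u^l,$$
where $\Lambda(f)$ is the von Mangoldt function. Then $\Theta(u,\chi)=L(u,\chi)$ for $\chi\ne1$. Let $\psi$ be a non-trivial additive character of $\F_q$, and let $\Psi(x)$ be $\psi$ of the coefficient of $T^{m-1}$ in $x\in R$. For $\chi\neq1$ the Gauss sum satisfies
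\begin{equation}\label{eq:gauss}
\tau(\chi):=\sum_{x\in R^\times}\chi(x)\Psi(x)=\Theta_{m-1}(\chi)\sum_{c\in\F_q^\times}\chi(c)(\psi(c)-1).
\end{equation}

For $0<k<N$ write $k=ds_0$ with $d=(k,N)$. Let $N'$ be the largest divisor of $N$ coprime to $N/d$, and let $s\equiv s_0\bmod N/N'$, $s\equiv 1\bmod N'$. The automorphism $\sigma_k\colon\zeta\mapsto\zeta^s$ of $\Q(\zeta)$ sends $\omega^d$ to $\omega^k$. Our first lemma is a form of the principle that small cyclotomic integers are short sums of roots of unity (see~\cite{Lo}).

\begin{lemma}\label{lem:sparse}
For each divisor $d<N$ of $N$, let $\gamma_d\in\Z[\zeta]$ have all its conjugates of modulus $\leq H$. Define $F$ by $F(1)=0$ and $F(\omega^k)=\sigma_k(\gamma_{(k,N)})$. Then $\|F\|_1\lesssim H^2$.
\end{lemma}

\begin{proof}
Fix $d$ and write $\gamma_d=h(\zeta)$ with $h\in\Z[X]$. For each prime $\ell\mid N$ choose a multiple $x_\ell$ of $N/\ell$ modulo $N$. The function
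$$s\longmapsto h(\zeta^s)\prod_{\ell\mid N}(1-\zeta^{sx_\ell})$$
on $\Z/N\Z$ vanishes off the units, is at most $d(N)H$ in modulus, and has integer Fourier coefficients. By Parseval, the sum of their absolute values is at most $d(N)^2H^2$. Averaging over the $x_\ell$, we get the same bound for $s\mapsto h(\zeta^s)\one_{(s,N)=1}$.

Now let $s$ be attached as above to $s_0\in[0,N/d)$. It is a unit exactly when $(s_0,N/d)=1$. As a function of $s_0$, each $\zeta^{sx}$ has the form $\e(\theta s_0+\theta')$, so its Fourier coefficients on $\Z/(N/d)\Z$ have absolute sum $O(\log N)$. Finally each function $\omega^k\mapsto\one_{d\mid k}\,\e(jk/N)$ has norm $\|\cdot\|_1$ equal to $1$. Summing over $d$ completes the proof.
\end{proof}

For each $d$ fix a factorization $L(u,\omega^d)=A^{(d)}B^{(d)}$ over $\Q(\zeta)$, with constant terms $1$, in which the smaller of the two degrees is as large as possible. The factors have coefficients in $\Z[\zeta]$. Define $A,B\in\C[R^\times][u]$ to have the values $\sigma_kA^{(d)}$, $\sigma_kB^{(d)}$ at $\omega^k$, and the values $\Theta(u,1)$, $1$ at the trivial character. Thus $\Theta=AB$. With $\partial=u\frac{\rm d}{{\rm d}u}$, put
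$$U=B\,\partial A-A\,\partial B,\qquad V=\partial\Theta,\qquad W=4\,\partial A\,\partial B,$$
so that
\begin{equation}\label{eq:quadric}
V^2-U^2-\Theta W=0.
\end{equation}
Let $Y$ be the part of degree $<m$ of $U/\Theta=\partial A/A-\partial B/B$. We call a Laurent polynomial $F$ with $O(m)$ terms \emph{tame} if $\|F_l\|_1\lesssim q^l$ and $\|F_l\|_2\lesssim q^{l/2}$ for all $l$.

\begin{lemma}\label{lem:tame}
The polynomials $\Theta,U,V,W,Y$ are tame. If $F$ is one of the first four, then $x\mapsto F_l[x]$ is a linear combination of additive characters of $R$ whose coefficients have absolute sum $\lesssim1$.
\end{lemma}

\begin{proof}
Let $\chi\neq1$. By~\eqref{eq:lindelof} we have $\Theta_l(\chi)\lesssim q^{l/2}$, and the $l$-th coefficients of $\partial A/A$ and $\partial B/B$ at $\chi$ are at most $mq^{l/2}$. Hence $F_l(\chi)\lesssim q^{l/2}$ for all five polynomials, and the same holds for the conjugates of these numbers. Moreover $|F_l(1)|\leq mq^l$. Lemma~\ref{lem:sparse} and Parseval now give tameness.

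If $F\in\{\Theta,U,V,W\}$, then $F_l(\chi)$ is an integer combination of products of $l$ of the $m-1$ inverse roots of $L(u,\chi)$, no root being used twice. So $q^{1-l}F_l(\chi)\Theta_{m-1}(\overline\chi)$ is an algebraic integer, and its conjugates are $\lesssim q^{(m-l)/2}$. Put $\widehat F_l(y)=\sum_xF_l[x]\Psi(xy)$. Then
$$\sum_{y\neq0}\widehat F_l(y)\overline\chi(y)=F_l(\chi)\tau(\overline\chi).$$
By~\eqref{eq:gauss} and Lemma~\ref{lem:sparse} we get $\sum_y|\widehat F_l(y)|\lesssim q^{l}q^{m-l}=q^m$; the trivial character and the term $y=0$ contribute only $O(mq^l)$. Fourier inversion on $R$ finishes the proof.
\end{proof}

The next two lemmas show that a product set contains few primes.

\begin{lemma}\label{lem:linear}
Let $r\geq2$, $n\geq 0$, $j=m-1-n$ and $0\leq\lambda\leq j$. Suppose that $x_1,\dots,x_r\in R^\times$ satisfy no non-trivial relation $\sum g_ix_i=0$ with all $\deg g_i<\lambda$. Let $\mathcal Y$ be the space of $y\in R$ with $\deg(x_iy)\leq n$ for all $i$. Then either $\dim\mathcal Y\leq m-2j-(r-2)\lambda$, or the vectors $(x_iy)_i\in\F_q[T]^r$ with $y\in\mathcal Y$ are all polynomial multiples of a single vector.
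\end{lemma}

\begin{proof}
Let $I_s\subset R$ be spanned by the $x_iT^a$ with $0\le a<s$, and let $\iota(s)=\dim I_s$. For $s\geq1$ we have $I_{s+1}=I_s+TI_s$ and $TI_{s-1}\subset I_s\cap TI_s$, so $\iota$ is concave. Also $\iota(\lambda)=r\lambda$. Pair $x,y\in R$ by taking the coefficient of $T^{m-1}$ in $xy$. For $s\le m$, the orthogonal complement of $I_s$ consists of the $y$ with all $\deg(x_iy)<m-s$. Hence $e:=\dim\mathcal Y=m-\iota(j)$.

If $\iota(j+1)-\iota(j)\geq2$, then $\iota(j)\geq r\lambda+2(j-\lambda)$, which is the first alternative. Otherwise we may assume $e\geq1$, and then $\iota(j+e-1)<m$. So there is $y_0\ne0$ with all $\deg(x_iy_0)\leq n-e+1$, and $y_0,\dots,T^{e-1}y_0$ is a basis of $\mathcal Y$.
\end{proof}

Until the end of the proof of Proposition~\ref{prop:owner}, we fix $0<\eps<1$ and assume that
\begin{equation}\label{eq:range}
m\ll n\leq(1-\eps)m.
\end{equation}
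The letters $c,c',c''$ denote small positive constants depending only on $\eps$. The terms $o(m)$, and how large $m$ must be, may also depend on the implied constant in~\eqref{eq:range}. With $\M_l=\emptyset$ for $l<0$, we have
\begin{equation}\label{eq:overlap}
|\{Q\in\cP_n:zQ\in\M_{n+l}\}|\ll q^{n-\eps n/2}\qquad(l\leq\eps n/4,\ z\in R^\times\smallsetminus\M_l).
\end{equation}
To see this, apply Lemma~\ref{lem:linear} to $(1,z)$, with $\lambda=0$ and with $n+\max(l,0)$ in place of $n$. The first alternative gives the bound. In the second, if two distinct primes occur then the first entry of the generating vector is constant, and so $z\in\M_l$.

\begin{lemma}\label{lem:bilinear}
Let $r=\lceil8/\eps\rceil$ and $\mu=\eps n/40$. Let $i,i'\geq\mu$ be integers with $|i+i'-n|\leq\mu$. If $X,X'\subset R^\times$ have at most $q^i$ and $q^{i'}$ elements respectively, then
$$|\{(x,y)\in X\times X':xy\in\cP_n\}|\ll q^{i+i'-\mu/r}.$$
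\end{lemma}

\begin{proof}
Put $\lambda=\lfloor(i-\mu/2)/r\rfloor$, so that $1\leq\lambda\leq\eps m/8$. Call $(x_1,\dots,x_r)$ free if it satisfies the hypothesis of Lemma~\ref{lem:linear}. For a free tuple, at most $q^{i'-\mu}$ elements $y$ make all the $x_ay$ lie in $\cP_n$. Indeed the second alternative allows at most one such $y$, since $x_1y$ and $x_2y$ are distinct primes. In the first alternative,
$$m-2j-(r-2)\lambda=n+1-j-r\lambda+2\lambda\leq i'+\tfrac32\mu-\tfrac34\eps m+O(r)\leq i'-\mu.$$
Let $\nu(y)$ be the number of $x\in X$ with $xy\in\cP_n$. When a free tuple is built one entry at a time, at most $q^{r\lambda}$ values are excluded at each step. So if $\nu(y)\geq2q^{r\lambda}$, at least $(\nu(y)/2)^r$ free tuples can be formed from these $x$. By H\"older's inequality,
\[\sum_{y\in X'}\nu(y)\leq2q^{r\lambda+i'}+2q^{i'(1-\frac1r)}\big(q^{ir}q^{i'-\mu}\big)^{\frac1r}\ll q^{i+i'-\mu/r}.\qedhere\]
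\end{proof}

Define a linear operator $\pi_n$ on Laurent polynomials by
$$(\pi_nF)_l[z]=\E_{Q\in\cP_n}F_{n+l}[zQ],\qquad\text{that is,}\qquad(\pi_nF)_l(\chi)=F_{n+l}(\chi)\,\E_{Q\in\cP_n}\overline\chi(Q).$$
Write $F\equiv_hG$ if $\|F_l-G_l\|_\infty\lesssim q^{-h}$ for all $l\leq h$. Then $F\equiv_hG$ implies $\pi_nF\equiv_{h-n}\pi_nG$. The next lemma says that $\pi_n$ behaves like a derivation. It also says that $\Theta,U,V,W$ do not distinguish primes from products of two primes.

\begin{lemma}\label{lem:calculus}
There is $c=c(\eps)\in(0,\eps/20]$ such that the following holds, with $\equiv$ meaning $\equiv_{cn}$.
\begin{enumerate}
\item $\pi_n\Theta\equiv\Theta$, $\ \pi_nV\equiv V+n\Theta$ and $\pi_n\Lambda\equiv n$.
\item For each tame $F$ there is a tame $D_nF$ with $D_nF\equiv\pi_nF$.
\item For tame $F,G$ we have $\pi_n(FG)\equiv F\,D_nG+G\,D_nF$.
\item If $F\in\{\Theta,U,V,W\}$ and $n\leq n'<m-n$, then $\pi_n\pi_{n'}F\equiv\pi_{n+n'}F$.
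\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $z\in\M_l$ the coefficients at $z$ agree exactly. For other $z$, apply~\eqref{eq:overlap}.

(2) Let $h=\eps n/20$. For $l\leq h$ let $(D_nF)_l$ be the restriction of $(\pi_nF)_l$ to the set $\mathcal H$ where its coefficients have modulus $\geq q^{-h}$. For $l>h$ let $(D_nF)_l=0$. Then $D_nF\equiv_h\pi_nF$.

Take $\mathcal H'\subset\mathcal H$ with $|\mathcal H'|\leq q^{3h}$. By~\eqref{eq:overlap}, each set $z\cP_n$ with $z\in\mathcal H'$ shares $\ll q^{n-7h}$ points with the others. By Cauchy--Schwarz these points contribute $\lesssim q^{(l-7h)/2}\leq q^{-3h}$ to $(\pi_nF)_l[z]$, which is less than half its modulus. The remaining parts of the sets $z\cP_n$ are disjoint, so
$$\sum_{z\in\mathcal H'}|(\pi_nF)_l[z]|^a\leq2^a\|F_{n+l}\|_a^a/|\cP_n|\lesssim q^l\qquad(a=1,2).$$
The case $a=1$ gives $|\mathcal H'|\lesssim q^{2h}$. Hence $|\mathcal H|\leq q^{3h}$, we may take $\mathcal H'=\mathcal H$, and $D_nF$ is tame.

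(3) Let $r$ and $\mu=h/2$ be as in Lemma~\ref{lem:bilinear}, and put $\kappa=\mu/(3r)$. We prove the congruence with parameter $\kappa/2$. The $l$-th coefficients of both sides have norm $\|\cdot\|_\infty\lesssim q^l$, so we may assume $|l|\leq\kappa/2$. On the left we have the sum of the elements $T_i[z]=\E_Q(F_iG_{i'})[zQ]$ over $i+i'=n+l$.

Suppose that $i,i'>\mu$. The coefficients of $F_i$ of modulus $>q^\kappa$ have absolute sum $\lesssim q^{i-\kappa}$, so they contribute $\lesssim q^{l-\kappa}$ to $T_i[z]$. The absolute values of the others are bounded by $q^{\kappa+o(m)}$ times a convex combination of indicator functions of sets of size $\leq q^i$. The same applies to $G_{i'}$. Lemma~\ref{lem:bilinear} then gives
$$\|T_i\|_\infty\lesssim q^{l-\kappa}+q^{2\kappa+l-\mu/r}\ll q^{-\kappa/2}.$$

For $i\leq\mu$ write $T_i=F_i(\pi_nG)_{l-i}$, and compare it with $T_i'=F_i(D_nG)_{l-i}$. If $|i|\leq\mu$, then $\|T_i-T'_i\|_\infty\lesssim q^{\mu-h}$. If $i<-\mu$, then both have norm $\lesssim q^{(l+i)/2}$, because $\|(\pi_nG)_j\|_\infty\lesssim q^{j/2}$ by Cauchy--Schwarz. Finally, for $i>\mu$ we have $\|T_i'\|_\infty\leq\|F_i\|_2\|(D_nG)_{l-i}\|_1\lesssim q^{l-i/2}$. So the terms with $i\leq\mu$ add up to $(F\,D_nG)_l$, with an acceptable error. By symmetry those with $i'\leq\mu$ add up to $(G\,D_nF)_l$.

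(4) Put $s=n+n'$. By Lemma~\ref{lem:tame} it suffices to show that, for any additive character of $R$, its averages over $\cP_s$ and over the products $QQ'$ with $(Q,Q')\in\cP_n\times\cP_{n'}$ differ by $\lesssim q^{-n/2}$. We argue as Hayes~\cite{Ha} does. The character sends $f$ to $\psi$ of the coefficient of $T^{-1}$ in $\xi f$, for some $\xi\in\F_q((T^{-1}))$. By Dirichlet's theorem there are polynomials $a,g$ with $\deg g\leq s/2$ and $\deg(\xi-a/g)<-s/2-\deg g$. On $\M_s$ the character therefore depends only on $f\bmod g$ and on at most $s/2-\deg g+1$ coefficients following the leading one.

For $f$ coprime to $g$, these data form a multiplicative group of order $\leq q^{s/2+1}$. The expansion of our function in characters of this group has coefficients of absolute sum $\ll q^{s/4}$. By Weil's theorem, both averages of a non-trivial character of the group are $\lesssim q^{-s/2}$. Both averages of the trivial character are $1+O(mq^{-n})$. This proves the claim.
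\end{proof}

For $n\geq1$ put $t_n^*(\chi)=-nq^{-n/2}\sum_{Q\in\cP_n}\chi(Q)$ and $t^*_{-n}=\overline{t_n^*}$.

\begin{proposition}\label{prop:owner}
For each $\chi$ one can choose one of $A(u,\chi)$ and $B(u,\chi)$ with the following property. Let $\cB_\chi\subset\cZ_\chi$ be the multiset of angles of the chosen factor, and let $b_n(\chi)=\sum_{\beta\in\cB_\chi}\e(n\beta)$. For every $\eps$ there is $c''>0$ such that, in the range~\eqref{eq:range},
$$\E[b_{n+l}\,t^*_{-n}H]\ll q^{-c''n}\qquad\text{whenever }|l|\leq c''n\text{ and }\|H\|_1\leq q^{c''n}.$$
\end{proposition}

\begin{proof}
Write $F\simeq G$ if for some $c'$ we have $|F(u,\chi)-G(u,\chi)|\leq q^{-c'n}$ on the circle $|u|=q^{-3/4}$, for all but a proportion $q^{-c'n}$ of the $\chi$. For tame $F$ the maximum of $|F(u,\chi)|$ on this circle has mean $\lesssim1$. So by Markov's inequality $\simeq$ is preserved under multiplication by tame elements. By~\eqref{eq:lindelof} it is also preserved under division by $\Theta$.

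Suppose that $F$ is a sum of $O(1)$ products of two tame elements, and that $F\equiv_h0$ with $h\gg_\eps n$. Then $\E|F_l|\lesssim q^{l/2}$ for $l>h$, while $\|F_l\|_2\lesssim\min(q^l,q^{(l-h)/2})$ for $l\leq h$. Hence $\sum_lq^{-3l/4}\E|F_l|\lesssim q^{-h/4}$, and so $F\simeq0$.

Let $c$ be given by Lemma~\ref{lem:calculus} for $\eps/2$, and put $y_a=a^{-1}D_aY$. We claim that
\begin{equation}\label{eq:yy}
y_ay_b\simeq1\qquad\text{if }n\ll_\eps a\leq cb/2\text{ and }b\leq(1-\eps)m.
\end{equation}
Let $\mathbf X=(\Theta,U,V,W)$, and let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form for which~\eqref{eq:quadric} reads $\langle\mathbf X,\mathbf X\rangle=0$. Applying $\pi_j$ and Lemma~\ref{lem:calculus}(3), we get
$$\langle\mathbf X,D_j\mathbf X\rangle\equiv_{cj}0\qquad(j=a,\ b,\ a+b).$$
Applying $\pi_a$ to the case $j=b$ gives
$$\langle\mathbf X,D_aD_b\mathbf X\rangle+\langle D_a\mathbf X,D_b\mathbf X\rangle\equiv_{ca}0.$$
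Parts (2) and (4) show that $D_aD_b\mathbf X\simeq D_{a+b}\mathbf X$. Therefore $\langle D_a\mathbf X,D_b\mathbf X\rangle\simeq0$, and so
$$\langle D_a\mathbf X-\mathbf X,\,D_b\mathbf X-\mathbf X\rangle\simeq0.$$
Now $U$ and $\Theta Y$ agree in degrees $<m$. By parts (1) and (3), for $j=a,b$ the first three entries of $D_j\mathbf X-\mathbf X$ are $\simeq(0,\ j\Theta y_j,\ j\Theta)$. Thus $ab\,\Theta^2(1-y_ay_b)\simeq0$, which proves~\eqref{eq:yy}.

We may assume that $\eps\leq1/2$. Take $n_1=\lfloor cn/4\rfloor$, $n_0=\lfloor cn_1/4\rfloor$ and $n^*=\lfloor m/2\rfloor$. Applying~\eqref{eq:yy} to $(n_0,n_1)$, $(n_0,n)$, $(n_1,n)$ and $(n_1,n^*)$ gives $y_n^2\simeq1$ and $y_n\simeq y_{n^*}$. The circle is connected, so $y_n\simeq s$ for some function $s(\chi)\in\{\pm1\}$. The class of $y_{n^*}$ under $\simeq$ does not depend on the choice of $D_{n^*}Y$. We may therefore fix $s$ once and for all, using $\eps=1/2$ and $n=n^*$, and we put $s(1)=1$. By Cauchy's formula, and the bound $|(y_n)_l(\chi)|\lesssim q^l$ for the exceptional $\chi$, there is $c'$ with
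\begin{equation}\label{eq:sign}
\|(y_n)_l-s\one_{l=0}\|_2\leq q^{-c'n}\qquad(|l|\leq c'n).
\end{equation}

Let $c''$ be small enough, and put $w=(y_n)_0$, so that $\|w\|_1\lesssim1$. Up to errors $O(q^{-2c''n})$, we have successively
$$\E[Hs\,(\pi_nY)_l]=\E[Hw\,(\pi_nY)_l]=n\,\E[Hw\,(y_n)_l]=n\one_{l=0}\,\E H=\E[H(\pi_n\Lambda)_l].$$
The first step uses~\eqref{eq:sign} and Weil's bound $(\pi_nY)_l(\chi)\lesssim q^{l/2}$ for $\chi\neq1$; the trivial character contributes $\lesssim q^{n-m+2c''n}$. The second uses $\|Hw\|_1\lesssim q^{c''n}$ and Lemma~\ref{lem:calculus}(2). The third uses~\eqref{eq:sign}, and the last uses Lemma~\ref{lem:calculus}(1).

Choose $B$ if $s(\chi)=1$ and $A$ otherwise. Then $\Lambda_j-sY_j=-2q^{j/2}b_j+O(1)$ for $0<j<m$. Since $\E_{Q\in\cP_n}\overline\chi(Q)=-t^*_{-n}q^{n/2}/(n|\cP_n|)$, the proposition follows.
\end{proof}

We also need some standard moment bounds. Cut $\R/\Z$ into $m$ equal arcs $I$, and let $\nu_I(\chi)$ be the number of elements of $\cZ_\chi$ in $I$. For odd $j$ let $S_j(x)=\frac1j\sum_{|n|<j/2}\e(nx)$. Let $m_1$ and $m_2$ be the largest odd integers not exceeding $m$ and $m/3$ respectively, and put $\mathcal K(x)=\sum_{\theta\in\cZ_\chi}S_{m_2}(x-\theta)^2$.

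\begin{lemma}\label{lem:moments}
We have $\|t_n^*\|_2^2\leq n$ for $0<n<m$, and $\sum_{0<n<m}\|t_n-t_n^*\|_2\ll1$. If $|w_n|\leq1$, then $\E|\sum_{0<|n|<m/2}w_nt_n^*|^4\ll m^4$. Moreover
$$\E\,\mathcal K(x)^4\ll1,\qquad\E\sum_I\nu_I^4\ll m,\qquad\sum_{|n|\leq m}\|b_n\|_2^2\ll m^2.$$
\end{lemma}

\begin{proof}
The bounds involving only $t^*_n$ follow from orthogonality and unique factorization. For $\chi\neq1$, the difference $t_n-t_n^*$ consists of the contribution of squares of primes and of a term $O(q^{-n/6})$. The former is bounded and has mean square $\ll nq^{-n/2}$. At $\chi=1$ the difference is $O(q^{n/2})$. This gives the bound for $\sum\|t_n-t_n^*\|_2$, and also $\sum_{0<n<m/2}(\E|t_n-t_n^*|^4)^{1/4}\ll1$.

Since $\mathcal K(x)=\frac1{m_2}\sum_{|n|<m_2}(1-|n|/m_2)t_{-n}\e(nx)$, the bound for $\mathcal K$ follows. Next, $\nu_I\ll\mathcal K(x)$ for $x\in I$. Finally, the Fej\'er kernel of degree $2m$ gives $\sum_{|n|\leq m}|b_n|^2\ll m\sum_I\nu_I^2$.
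\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:factor}]
It suffices to show that $\E b_0=o(m)$. Indeed, by our choice of factorization every divisor of $L(u,\chi)$ over $\Q(\zeta)$ has degree $\leq b_0+1$ or $\geq m-2-b_0$. Multiplying in the irreducible factors one at a time, we find one of degree $\geq m-3-2b_0$.

We begin with Montgomery's use of the Fej\'er kernel~\cite{Mo}. Let $\sum'_\theta$ denote the sum over $\cZ_\chi$ with one copy of $\beta$ removed. As $t_0\leq m_1$, Lemma~\ref{lem:moments} gives
$$\Sigma:=\E\sum_{\beta\in\cB_\chi}\sideset{}{'}\sum_\theta S_{m_1}(\beta-\theta)^2\leq\frac2{m_1}\sum_{0<n<m}|\E[b_nt^*_{-n}]|+O(1).$$
The terms with $\eps m\leq n\leq(1-\eps)m$ are negligible by Proposition~\ref{prop:owner}. The others contribute $O(\sqrt\eps\,m)$ by Cauchy--Schwarz. Since $\eps$ is arbitrary, $\Sigma=o(m)$.

Now write $S_{m_1}S_{m_2}(x)=\frac1{m_1}\sum_nw_n\e(nx)$. Then $0\leq w_n\leq1$, with $w_n=1$ for $|n|\leq m/4$ and $w_n=0$ for $|n|>2m/3$. For a small fixed $\eta>0$ put
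$$F(x)=\frac1{m_1}\sum_{n\neq0}w_nt_{-n}\e(nx),\quad G(x)=\frac1m\sum_{0<|l|\leq\eta m}t^*_{-l}\e(lx),\quad J=\E\sum_{\beta\in\cB_\chi}F(\beta)G(\beta).$$
We estimate $J$ in two ways. First, $F(\beta)=\sum'_\theta S_{m_1}S_{m_2}(\beta-\theta)+O(1/m)$. By Bernstein's inequality and Lemma~\ref{lem:moments}, both $\sum_I\sup_IG^4$ and $\sum_I\sup_I\mathcal K^4$ have mean $\ll m$. The Cauchy--Schwarz and H\"older inequalities therefore give
\begin{equation}\label{eq:Jsmall}
|J|\leq\Sigma^{\frac12}\Big(\E\sum_I\nu_I\sup_I(G^2\mathcal K)\Big)^{\frac12}+O(1)=o(m).
\end{equation}

Secondly, $\sum_\beta|G(\beta)|$ has mean square $\ll m^2$, so replacing $t_{-n}$ by $t^*_{-n}$ changes $J$ by $O(1)$. Let $C=1/c''$, with $c''\le 1$ given by Proposition~\ref{prop:owner} for $\eps=1/3$, and assume that $C\eta\leq1/8$. Taking $H=t^*_{-l}$ there shows that the terms with $|n|\geq C\eta m$ are negligible. Hence
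$$J=\sum_{|j|\leq2C\eta m}\E[b_jH_j]+O(1),\qquad H_j=\frac1{mm_1}\sum_{\substack{n+l=j\\0<|n|<C\eta m,\ 0<|l|\leq\eta m}}t^*_{-n}t^*_{-l}.$$
Distinct rational functions $Q_1^{\pm1}Q_2^{\pm1}$ occurring here are distinct modulo $P$, and each one other than $1$ occurs at most twice. So $\E H_0=\eta^2+o(1)$, the other $H_j$ have mean zero, and every $H_j$ has variance $\ll\eta^3/m$.

Fix a small $\kappa>0$. By Lemma~\ref{lem:moments} and the pigeonhole principle, one of the values $\eta=(\kappa/8C)^i$ with $1\leq i\leq1/\kappa$ satisfies
$$\sum_{\kappa\eta m<|j|\leq2C\eta m}\|b_j\|_2^2\ll\kappa m^2.$$
Apply Cauchy--Schwarz separately to this range and to $|j|\leq\kappa\eta m$. We obtain
$$J=\eta^2\,\E b_0+O(\sqrt\kappa\,\eta^2m)+o(m).$$
By~\eqref{eq:Jsmall}, $\E b_0\ll\sqrt\kappa\,m$ for large $m$. As $\kappa$ is arbitrary, the theorem follows.
\end{proof}

\section{Relations between zeros: Proof of Theorem~\ref{th:all}}\label{sec:relations}

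Let $\cG$ be the set of non-zero $k\in\Z/N\Z$ such that $(k,N)\leq m\,d(N)$ and $L(u,\omega^k)$ has an irreducible factor over $\Q(\zeta)$ of degree $\geq(1-\eps_m)m$. By Theorem~\ref{th:factor} we can choose $\eps_m\to0$ so that $|\cG|\sim N$. For $k\in\cG$ this factor is unique, and we let $Z_k$ be the set of its inverse roots. An automorphism of $\overline\Q$ with $\zeta\mapsto\zeta^s$ maps $Z_k$ onto $Z_{sk}$. In particular $\cG$ is stable under multiplication by units, and each orbit has $N^{1-o(1)}$ elements.

Write $q^m=p^M$. For $0<k<N$, with sum of digits $s_p(k)$ in base $p$, put
$$\rho(k)=\frac{s_p(k)}{(p-1)M}-\frac12=\frac1M\sum_{0\le i<M}\Big(\Big\{\frac{p^ik}N\Big\}-\frac12\Big).$$
This is an odd function of $k$ modulo $N$. Stickelberger's theorem~\cite[Prop.~6.13]{Wa} states that $v(\tau(\omega^{-k}))=m(\rho(k)+\frac12)$. Each inverse root $\alpha$ of $L(u,\omega^k)$ satisfies $0\leq v(\alpha)\leq1$. By~\eqref{eq:gauss}, the sum over all of them is
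\begin{equation}\label{eq:stick}
\sum_\alpha(1-v(\alpha))=m\big(\rho(k)+\tfrac12\big)+O(1).
\end{equation}
For $k\in\cG$ the mean of $v$ on $Z_k$ is therefore $\frac12-\rho(k)+o(1)$.

Fix $r$. Call $(k_1,\dots,k_r)\in\cG^r$ \emph{dependent} if $\alpha_1\cdots\alpha_r=q^{r/2}$ for some $\alpha_i\in Z_{k_i}$. Apply to this relation all the automorphisms with $\zeta\mapsto\zeta^s$, take valuations and average. Since $\Gal(\overline\Q/\Q(\zeta))$ is transitive on each $Z_k$, a dependent tuple satisfies
\begin{equation}\label{eq:relation}
\rho(sk_1)+\dots+\rho(sk_r)=o(1)\qquad\text{for all }s\in(\Z/N\Z)^\times.
\end{equation}

\begin{lemma}\label{lem:graph}
Fix $r$ and $0<\delta<1$. There is a graph on $\cG$ (loops allowed), invariant under multiplication by units and with all degrees $\lesssim N^\delta$, such that each entry of a dependent $r$-tuple is adjacent to an entry in another position.
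\end{lemma}

\begin{proof}
Let $d\in\cG$ divide $N$, and let $\Omega$ be the set of units $s$ with $\rho(sd)\leq-\delta/3$. By~\eqref{eq:sieve} there are $N^{1-\delta-o(1)}$ units $1\leq s\leq N^{1-\delta}/d$. For these, $sd$ has at most $(1-\delta)M+1$ digits. By Hoeffding's inequality only $O(N^{1-\delta-c})$ integers with that many digits have $\rho>-\delta/3$, for some $c=c(\delta)>0$. So $|\Omega|\geq N^{1-\delta-o(1)}$.

Join $d$ to each $k\in\cG$ with $\E_{s\in\Omega}\,\rho(sk)\geq\delta/(4r)$. For such $k$ there is $i<M$ for which the mean of $\{sp^ik/N\}-\frac12$ over $\Omega$ is at least $\delta/(4r)$. By the Erd\H os--Tur\'an inequality,
$$|\E_{s\in\Omega}\,\e(syp^ik/N)|\gg_{\delta,r}1\qquad\text{for some integer }1\leq y\ll_{\delta,r}1.$$
By Parseval, $yp^ik$ then lies in a set of $\ll N/|\Omega|$ residues. So there are $\lesssim N^\delta$ such $k$.

Take the graph formed by all unit multiples of these edges, for all $d$. It has $\lesssim N^{1+\delta}$ edges, and degrees are constant on orbits, so all degrees are $\lesssim N^\delta$. Given an entry of a dependent tuple, we may multiply the tuple by a unit so that this entry is a divisor $d$ of $N$. Averaging~\eqref{eq:relation} over $\Omega$ shows that another entry is joined to $d$.
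\end{proof}

Call a tuple \emph{paired} if its positions can be split into pairs, each of sum zero.

\begin{lemma}\label{lem:paired}
For fixed $r$ there is $c>0$ such that only $O(N^{r/2-c})$ dependent $r$-tuples have sum zero and are not paired.
\end{lemma}

\begin{proof}
By Hoeffding's inequality there is $c_0>0$ such that $\rho(k)\geq1/(3r)$ for only $O(N^{1-c_0})$ residues $k$. Let $\eta=\min(1/20,c_0/(2r))$, and apply Lemma~\ref{lem:graph} with $\delta=\eta/(2r)$. The positions of a dependent tuple fall into connected components of size at least $2$. The number of tuples with fewer than $r/2$ components is $\lesssim N^{(r-1)/2+r\delta}$. After reordering, the other tuples consist of $w=r/2$ edges $(k_i,k_i')$. The sums $h_i=k_i+k_i'$ add up to zero and are not all zero.

The number of edges with a given sum depends only on the additive order $e$ of that sum, so it is $\lesssim N^{1+\delta}/\phi(e)$. Each $h_i$ is determined by the other edges. Hence the tuples in which some $h_i$ has order $>N^\eta$ number $\lesssim N^{w+w\delta-\eta}$.

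There remain at most $N^{r\eta}$ choices of $(h_i)$. Fix one of them, say with $h_1\neq0$ of order $e\leq N^\eta$, and fix $k_1$. We claim that there is a unit $s$ with
\begin{equation}\label{eq:witness}
\rho(sk_1)+\rho(sk_1')\leq-\tfrac12+2\eta+o(1).
\end{equation}
We may assume that $k_1=d$ divides $N$. Choose a sign with $\rho(\pm h_1)\leq0$. By~\eqref{eq:sieve} there is a unit $s\equiv\pm1\bmod e$ with $1\leq s\lesssim e$. For all but $(2\eta+o(1))M$ indices $i<M$ we have $p^isd/N<1/e\leq\{p^ish_1/N\}$, and therefore
$$\{p^isk_1/N\}+\{p^isk_1'/N\}=\{\pm p^ih_1/N\}.$$
For the other indices the left side exceeds the right by at most $1$. This proves~\eqref{eq:witness}.

By~\eqref{eq:relation}, some entry $k$ of one of the other edges satisfies $\rho(sk)\geq1/(3r)$. So this last case contributes $O(N^{r\eta+w-c_0})$ tuples.
\end{proof}

For $k\in\cG$ put
$$\xi_k(n)=\frac1{\sqrt{Nm}}\sum_{\alpha\in Z_k}\Big(\frac\alpha{\sqrt q}\Big)^n,\qquad X^\flat(n,a)=-\sum_{k\in\cG}\omega^{-k}(a)\xi_k(n),\qquad\V^\flat(n)=\sum_{k\in\cG}|\xi_k(n)|^2.$$
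We have $\xi_{-k}=\overline{\xi_k}$ and $\E_n\V^\flat=1+o(1)$. Compared with~\eqref{eq:explicit}, the sum $X^\flat$ omits $o(Nm)$ zeros. By orthogonality, $Nm\,\E_n\E_a|X_P-X^\flat|^2$ is at most the sum of the squared multiplicities of the omitted zeros, each multiplicity being taken in its own $L$-function. Cauchy--Schwarz and the bound for $\E\sum_I\nu_I^4$ in Lemma~\ref{lem:moments} give
\begin{equation}\label{eq:flat}
\E_n\E_a|X_P(n,a)-X^\flat(n,a)|^2=o(1).
\end{equation}

\begin{proposition}\label{prop:clt}
Fix $\lambda,\lambda'\in\R$. Put $x_k=\lambda\xi_k(n)+\lambda'\xi_k(n')$ and $\mathcal W=\sum_{k\in\cG}|x_k|^2$. The distance between $\cN(0,\mathcal W)$ and the distribution of $\lambda X^\flat(n,a)+\lambda'X^\flat(n',a)$ over $a\in R^\times$ has mean $o(1)$ over $(n,n')$.
\end{proposition}

\begin{proof}
The $r$-th moment over $a$ is $(-1)^r\sum x_{k_1}\cdots x_{k_r}$, the sum being over tuples of sum zero. Only $O(N^{r/2-1})$ tuples are paired in more than one way. So the paired tuples contribute $\mu_r\mathcal W^{r/2}+O(m^r/N)$, where $\mu_r$ is the $r$-th moment of $\cN(0,1)$.

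Let $\Delta$ be the contribution of the other tuples. A product of the $x_k$ has mean zero over $(n,n')$ unless its indices form a dependent tuple. So $\E_{n,n'}|\Delta|^2$ is $\ll(m/N)^r$ times the number of dependent $2r$-tuples whose two halves have sum zero and are not paired. If such a $2r$-tuple is paired, then some pairs join the two halves. Their entries in the first half add up to zero, which leaves $O(N^{r-1})$ possibilities. Lemma~\ref{lem:paired} bounds the rest, so $\E_{n,n'}|\Delta|^2=o(1)$.

Thus each moment differs from that of $\cN(0,\mathcal W)$ by a quantity tending to $0$ in probability. Since $\mathcal W$ has bounded mean, the method of moments completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
Take $(\lambda,\lambda')=(1,0)$ and use~\eqref{eq:flat}, which also shows that $\V_P^{1/2}-(\V^\flat)^{1/2}$ tends to $0$ in mean square.
\end{proof}

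\section{Concentration of the variance: Proof of Theorem~\ref{th:main}}\label{sec:variance}

A subset of a multiplicative group is a \emph{Sidon set} if each element $\neq1$ is a ratio of two of its members in at most one way. For $0<k<N$, the reduction of $L(u,\omega^k)$ at $v$ is the reduction modulo $P$ of
$$z_k(u)=\sum_{l<m}u^l\sum_{f\in\M_l}f^k=\prod_{i=1}^{m-1}(1-\gamma_iu)\in\F_q[T][u].$$
The $\gamma_i$ are integral over $\F_q[T]$, and some may vanish. Extend the degree to $\overline K$; then $\deg\gamma_i\leq k$. Let $\mathcal R_k$ be the product of the non-zero elements among the $\gamma_i$ and the $\gamma_i\gamma_j-\gamma_{i'}\gamma_{j'}$. Up to sign this is the lowest non-zero coefficient of the monic polynomial with all these roots, whose coefficients are symmetric in the $\gamma_i$. So $\mathcal R_k$ is a non-zero element of $\F_q[T]$ of degree $\leq3km^4$.

We let $\mathcal E_\eps$ consist, for each $m$, of the primes of degree $m$ that divide $\mathcal R_k$ for some $k\leq q^{\eps m/3}$. There are $O(q^{\eps m})$ of them. From now on $P\notin\mathcal E_\eps$.

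\begin{lemma}\label{lem:sidon}
Fix $0<\delta\leq\eps/4$. Each orbit of the units in $\cG$ contains an element $k$ for which $Z_k$ has subsets $S,S'$ with the following properties:
\begin{enumerate}
\item $S$ is a Sidon set, $|S|=\delta m+o(m)$, and $v=0$ on $S$;
\item $v>2/3$ on $S'$, and $|Z_k\smallsetminus(S\cup S')|=o(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the orbit be $\{k:(k,N)=d\}$, and let $r=\lfloor\delta m\rfloor$. By~\eqref{eq:sieve} it contains some $k=wq^r-1$ with $1\leq w\lesssim1$.

We compute the Newton polygon of $z_k$ at infinity; this is an easy case of Sheats's theorem~\cite{Sh}. Expand $(T^l+\sum_{i<l}c_iT^i)^k$ and sum over the $c_i\in\F_q$. By Lucas's theorem, the surviving terms correspond to decompositions $k=k_0+\dots+k_l$ without carries in base $p$, in which $k_0,\dots,k_{l-1}$ are positive multiples of $q-1$. Such a term has degree $\sum_{i=1}^l(k-k_0-\dots-k_{i-1})$. A positive multiple of $q-1$ has digit sum at least $s_p(q-1)$, so $k_0+\dots+k_{i-1}\geq q^i-1$. Hence
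$$\deg\sum_{f\in\M_l}f^k\leq\sum_{i=1}^l(k+1-q^i).$$
For $l\leq r$ exactly one term has this degree, namely the one with $k_i=(q-1)q^i$ for $i<l$, and so equality holds. Thus we can number the roots so that $\deg\gamma_i=k+1-q^i$ for $1\leq i\leq r$.

The differences of these degrees are distinct, so $\gamma_1,\dots,\gamma_r$ form a Sidon set. As $P\nmid\mathcal R_k$, their reductions above $P$ are distinct, non-zero, and again form a Sidon set. Hence $L(u,\omega^k)$ has $r$ inverse roots with $v=0$ that form a Sidon set. Let $S$ consist of those that lie in $Z_k$. Since $m(\rho(k)+\frac12)=r+o(m)$, formula~\eqref{eq:stick} gives $\sum_{\alpha\in Z_k\smallsetminus S}(1-v(\alpha))=o(m)$. This proves (2).
\end{proof}

\begin{proposition}\label{prop:variance}
We have $\E_n|\V^\flat(n)-1|^2=o(1)$.
\end{proposition}

\begin{proof}
For $\beta\neq1$ let $\nu_k(\beta)$ be the number of $\alpha\in Z_k$ with $\beta\alpha\in Z_k$. Then $\sum_\beta\nu_k(\beta)\leq m^2$. Fix an orbit $\mathcal O\subset\cG$, and let $\overline\nu$ be the average of the $\nu_k$ over $k\in\mathcal O$. We have
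$$\sum_{k\in\mathcal O}|\xi_k(n)|^2=\frac{|\mathcal O|}{Nm}\Big(m+o(m)+\sum_{\beta\neq1}\overline\nu(\beta)\beta^n\Big).$$
By Minkowski's inequality it suffices to prove that $\|\overline\nu\|=o(m)$ uniformly in $\mathcal O$, where $\|\cdot\|$ is the $\ell^2$ norm in $\beta$. By Galois conjugation, $\|\nu_k\|$ and $\langle\nu_k,\overline\nu\rangle$ do not depend on $k\in\mathcal O$, and so the latter equals $\|\overline\nu\|^2$. Therefore
\begin{equation}\label{eq:bessel}
J\|\overline\nu\|\leq\|\nu_{k_0}+\dots+\nu_{k_{J-1}}\|\qquad\text{for any }k_0,\dots,k_{J-1}\in\mathcal O.
\end{equation}
Fix $J$, put $\delta_i=3^{-i}\eps/4$, and let $k_i,S_i,S_i'$ be given by Lemma~\ref{lem:sidon} with $\delta=\delta_i$.

Let $\sigma$ be a Haar random element of $\Gal(\overline\Q/\Q(\zeta))$, and put $\Phi(\beta)=\Prob(v(\sigma\beta)>1/2)$. If $\alpha,\beta\alpha\in Z_{k_i}$, then $\sigma\alpha$ and $\sigma(\beta\alpha)$ are each uniform on $Z_{k_i}$. Consequently
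\begin{equation}\label{eq:prob}
\begin{split}
\Prob\big(\sigma\alpha\in S_i,\ \sigma(\beta\alpha)\in S_i'\big)&=\Phi(\beta)+o(1),\\
\Prob\big(\sigma\alpha\in S_i,\ \sigma(\beta\alpha)\in S_i\big)&=\delta_i-\Phi(\beta)+o(1).
\end{split}
\end{equation}
For a given $\beta\ne 1$, the sum of the second probability over $\alpha$ is at most $1$, because $S_i$ is a Sidon set. Its sum over all $\alpha$ and $\beta$ is at most $|S_i|^2$. So $\nu_{k_i}$ is supported on $\{\Phi\leq\delta_i+o(1)\}$, and
\begin{equation}\label{eq:inner}
\nu_{k_i}(\beta)\ll\frac1{\delta_i}\quad\text{if }\Phi(\beta)\leq\tfrac23\delta_i,\qquad\qquad\sum_{\Phi(\beta)\leq2\delta_i/3}\nu_{k_i}(\beta)\ll\delta_im^2.
\end{equation}

Up to $O(m^2)$, the quantity $\|\nu_{k_0}\|^2$ counts the quadruples $\alpha,\beta\alpha,\beta'\alpha,\beta\beta'\alpha$ in $Z_{k_0}$ with $\beta,\beta'\neq1$. For such a quadruple, the first event in~\eqref{eq:prob} cannot occur for both $\beta$ and $\beta'$, since $v(\sigma(\beta\beta'\alpha))\leq1$. Hence $\Phi(\beta)+\Phi(\beta')\leq\delta_0+o(1)$, and one of $\beta,\beta'$ has $\nu_{k_0}\ll1/\eps$ by~\eqref{eq:inner}. By symmetry we get $\|\nu_{k_0}\|^2\ll m^2/\eps$. The same bound then holds for every $k\in\mathcal O$.

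Write $\nu_{k_i}=\nu_i'+\nu_i''$, where $\nu_i''$ is the restriction to $\{\Phi\leq2\delta_i/3\}$. The $\nu_i'$ have disjoint supports, so $\|\sum\nu_i'\|^2\ll Jm^2/\eps$. By~\eqref{eq:inner} we have $\langle\nu_i'',\nu_j''\rangle\ll3^{-|i-j|}m^2$, so $\|\sum\nu_i''\|^2\ll Jm^2$. Now~\eqref{eq:bessel} gives $\|\overline\nu\|^2\ll m^2/(\eps J)$ for large $m$, and $J$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Part (2) follows from Theorem~\ref{th:all}, Proposition~\ref{prop:variance} and~\eqref{eq:flat}.

For part (1), note that
$$\E_{n,n'}\Big|\sum_{k\in\cG}\xi_k(n)\overline{\xi_k(n')}\Big|^2=\frac1{(Nm)^2}\sum_{k,k'\in\cG}|Z_k\cap Z_{k'}|^2.$$
A term on the right vanishes unless $(k,-k')$ is dependent, so the right side is $o(1)$ by Lemma~\ref{lem:graph}. Hence in Proposition~\ref{prop:clt} we have $\mathcal W\to\lambda^2+\lambda'^2$ in probability. By~\eqref{eq:flat} and the Cram\'er--Wold theorem, the distribution of $(X_P(n,a),X_P(n',a))$ over $a$ tends in probability to the standard Gaussian on $\R^2$.

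Take $a_1,\dots,a_w$ independent and uniform, and put $\mathbf X(n)=(X_P(n,a_i))_{i\leq w}$. It follows that $(\mathbf X(n),\mathbf X(n'))$ tends in law to the standard Gaussian on $\R^{2w}$. If $h$ is a bounded continuous function on $\R^w$ with Gaussian mean zero, then
$$\E_{a_1,\dots,a_w}\big(\E_nh(\mathbf X(n))\big)^2=\E_{a_1,\dots,a_w}\E_{n,n'}\,h(\mathbf X(n))h(\mathbf X(n'))\longrightarrow0.$$
Applying this to a countable convergence-determining family of functions proves (1).
\end{proof}

\section{Two non-abelian families: Proof of Theorem~\ref{th:nonab}}\label{sec:nonab}

By Theorem~\ref{th:main}, $E(K_P/K)/\sqrt{Nm}$ converges in law to $\cN(0,1)$. By Lemma~\ref{lem:moments}, $\E[E(K_P/K)^2]\ll Nm$.

\begin{proof}[Proof of Theorem~\ref{th:nonab}]
(1) The roots of $C_P(X)-1/T$ form a torsor under the roots of the additive polynomial $C_P$. So $L\supset K_P$ and $G\subset R\rtimes R^\times$. The prime $P$ is totally ramified in $K_P$. At the place $T=0$ the roots have valuation $-q^{-m}$. Hence the inertia groups generate a group of order divisible by $Nq^m$. This shows that $G=R\rtimes R^\times$ and that $L$ has constant field $\F_q$.

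The irreducible characters of $G$ are those of $R^\times$ and one real character $\vartheta$ of degree $N$, which vanishes outside $R$ (see~\cite[\S3]{BFJ2}). If $a$ is the image of $g$ in $R^\times$, then~\eqref{eq:explicit} gives
$$E(n;L/K,g)=E(n;K_P/K,a)-\vartheta(g)t_n(\vartheta)+o_{n\to\infty}(1).$$
The second term vanishes for all but a proportion $1/N$ of the $g$, which gives the limit law.

The inertia group at $P$ contains a conjugate of a generator of $R^\times$, and the restriction of $\vartheta$ to $R^\times$ is the regular character. So the conductor of $\vartheta$ has degree $\geq m(N-1)$, and its $L$-function has degree $\geq m(N-1)-2N$. Thus $\sigma^2:=\E_n|t_n(\vartheta)|^2\gg Nm$, and by orthogonality $\E[E(L/K)^2]\ll\sigma^2$. The mean square of $E(n;L/K,1)$ is at least $(N\sigma-Nm)^2$. Keeping only $g=1$, we get $\E[E(L/K)^4]\gg N^4\sigma^4/|G|\gg N^2\sigma^4$.

(2) Let $p\mid m$, and let $P_0$ be a prime of degree $m/p$ whose roots have non-zero trace to $\F_p$. Then $P=P_0(T^p-T)$ is prime. This gives $\gg q^{m/p}/m$ primes with $P(T+1)=P(T)$, and almost all of them lie outside $\mathcal E_\eps$. The substitution $T\mapsto T+1$ changes $C_T$ into $C_{T+1}$, so it fixes $C_P$ whenever it fixes $P$. Hence $K_P/K_0$ is Galois. Its group $G$ contains $R^\times$ as a normal subgroup of index $p$, and the quotient acts on $R$ by field automorphisms with fixed field $\F_{q^{m/p}}$.

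For $g\in R^\times$, the class function $\frac{|G|}{|C_g|}\one_{C_g}$ is induced from $N\one_{\{g\}}$. Since Artin $L$-functions are invariant under induction,
$$E(n;K_P/K_0,g)=E(n;K_P/K,g)+o_{n\to\infty}(1).$$
The irreducible characters of $G$ of degree $>1$ are induced from $R^\times$, and so vanish outside it. There are $p(q^{m/p}-1)$ characters of degree $1$, and their $L$-functions have fewer than $m$ zeros each. By~\eqref{eq:explicit} and orthogonality,
$$\E_n\,\frac1{|G|}\sum_{g\notin R^\times}E(n;K_P/K_0,g)^2\ll q^{m/p}m^2=o(Nm).$$
So $E(K_P/K_0)/\sqrt{Nm}$ tends in law to $\cN(0,1)$ on the event $g\in R^\times$, which has probability $1/p$, and tends to $0$ on its complement.
\end{proof}

\end{document}
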